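\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Length}{Length}
\DeclareMathOperator{\TC}{TC}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Fundamental groups under positive isotropic curvature]{Virtual freeness of fundamental groups under positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Riemannian manifold of dimension $n\geq 4$ with positive isotropic curvature has virtually free fundamental group. This settles a conjecture of Gromov and Fraser in all dimensions. As a corollary, a finite cover is homeomorphic to $S^n$ or to a connected sum of copies of $S^{n-1}\times S^1$, and for $n=5,6$ it is diffeomorphic to one.

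The proof does not use Ricci flow. Following Sagman and Thalmaier in working on large disks, we show that stable minimal disks satisfy a linear isoperimetric inequality, so that the fundamental group is word hyperbolic. We also raise the Micallef--Moore lower bound on the index of harmonic spheres from $(n-3)/2$ to the sharp value $n-3$.
\end{abstract}
\maketitle

\section{Introduction}
A Riemannian manifold $M$ of dimension $n\geq 4$ has \textit{positive isotropic curvature} (PIC) if its complexified sectional curvature is positive on totally isotropic planes. Micallef and Moore \cite{MM} found this condition in the second variation of minimal surfaces. They proved that if $M$ is closed and PIC, then $\pi_k(M)=0$ for $2\leq k\leq n/2$, so that in the simply connected case $M$ is homeomorphic to a sphere.

The fundamental group can be large, since $S^{n-1}\times S^1$ is PIC and the condition survives connected sums \cite{MW}. Gromov \cite[\S 3]{Gr2} and Fraser \cite{Fr} conjectured that it is never much more complicated than in these examples: \textit{the fundamental group of a closed PIC manifold has a free subgroup of finite index}. A stronger conjecture of Schoen (see \cite{CTZ}) asserts that a finite cover of $M$ is diffeomorphic to $S^n$ or to a connected sum of copies of $S^{n-1}\times S^1$. There have been two main lines of attack.
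\begin{itemize}
\item Ricci flow with surgery classifies closed PIC manifolds for $n=4$, by Hamilton \cite{Ham}, Chen and Zhu \cite{CZ}, and Chen, Tang, and Zhu \cite{CTZ}. It also does so for $n\geq 12$, by Brendle \cite{Bre} and Huang \cite{Hu}. Chen \cite{Ch} extended Brendle's curvature estimates to $n\geq 9$. To our knowledge, the flow has not reached the lowest dimensions above $4$.
\item Minimal surfaces apply in every dimension, but have given less. Fraser \cite{Fr} proved that $\pi_1(M)$ contains no $\Z^2$. Fraser and Schoen \cite{FS} made this quantitative, and Li and Wang \cite{LW} recently ruled out closed covering stable minimal surfaces.
\end{itemize}
It was hoped that the conjecture would follow from a bound on the radius of stable minimal disks (see \cite{RW}). Chow and Wang \cite{CW} have now shown that a lower bound on the isotropic curvature gives no such bound.

In this paper, we prove the conjecture of Gromov and Fraser.

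\begin{thm}\label{thm: main}
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq 4$ with positive isotropic curvature. Then $\pi_1(M)$ is virtually free.
\end{thm}

Together with a theorem of Gadgil and Seshadri \cite{GS}, this gives Schoen's conjecture up to homeomorphism in every dimension, and as originally stated in dimensions $5$ and $6$.

\begin{cor}\label{cor: cover}
Let $M$ be as above, with $n\geq 5$. Then a finite cover of $M$ is homeomorphic to $S^n$ or to a connected sum of copies of $S^{n-1}\times S^1$. If $n=5$ or $n=6$, the cover is diffeomorphic to one of these manifolds.
\end{cor}

Theorem \ref{thm: main} is deduced from two results of independent interest. The first concerns minimal spheres.

\begin{thm}\label{thm: index}
Let $M$ be as in Theorem \ref{thm: main}. Every nonconstant harmonic map $S^2\to M$ has Morse index at least $n-3$. Consequently, $\pi_k(M)=0$ for $2\leq k\leq n-2$.
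\end{thm}

The bound in \cite{MM} is $(n-3)/2$. Both assertions of Theorem \ref{thm: index} are sharp: in $S^{n-1}\times S^1$, an equatorial $2$-sphere has index $n-3$, and $\pi_{n-1}\neq 0$. Our second result comes from minimal disks, and strengthens Fraser's theorem.

\begin{thm}\label{thm: hyperbolic}
Let $M$ be as in Theorem \ref{thm: main}. Then $\pi_1(M)$ is word hyperbolic.
\end{thm}

\begin{remark}
For $n=5$, Theorem \ref{thm: main} already follows from Theorem \ref{thm: index} and the work of Chodosh, Li, and Liokumovich \cite{CLL} on highly connected $5$-manifolds of positive scalar curvature. Theorem \ref{thm: hyperbolic} is what lets us treat all dimensions at once.
\end{remark}

\begin{remark}
Our method says nothing about exotic spheres. We therefore do not obtain the smooth form of Schoen's conjecture for $n\geq 7$.
\end{remark}

\subsection{On the proofs}
Our starting point for Theorem \ref{thm: hyperbolic} is the theorem of Sagman and Thalmaier \cite{ST} that a stable branched minimal immersion $\C\to\R^n$ is holomorphic, with no hypothesis on completeness or total curvature. Earlier arguments of this kind compactify the surface and split a vector bundle over it. They instead work on one large disk, with variations built from holomorphic data. They combine two variations into a pencil and choose the parameter by studying a quadratic polynomial, and they use the freedom to multiply the data by a holomorphic function; two steps below resemble these. We do not apply their theorem, but we carry the use of a large disk over to curved targets, where isotropic holomorphic sections lower the area by the formula of Micallef and Moore.

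A pencil of sections gives Theorem \ref{thm: index}. The proof in \cite{MM} looks for a subspace consisting entirely of isotropic holomorphic sections, and this costs half of the dimensions. However, every pencil of holomorphic sections on $S^2$ contains an isotropic one. Hence the second variation cannot be nonnegative on any pencil, and only one dimension is lost.

The large disk gives Theorem \ref{thm: hyperbolic}. We multiply a holomorphic frame of the normal bundle by a holomorphic matrix so as to make it unitary on the boundary. The frame then has constant bilinear products, which provides many isotropic sections. These sections may be huge in the interior. The main point is to cut them off only where they are small, and we do so by building their norm into the cut-off function.

The rest is topology. Hyperbolic groups satisfy the strong Novikov conjecture, so positive scalar curvature forces the fundamental class of $M$ to vanish in $H_n(\pi_1(M);\Q)$. By Theorem \ref{thm: index} and Poincar\'e duality, the cap product with this class is an isomorphism on second cohomology. So the group has rational cohomological dimension at most one. For the general structure of duality complexes with highly connected universal cover, see \cite{BBH}.

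\subsection{Destabilizing large disks}
In place of the radius bound disproved in \cite{CW}, we show that a minimal disk is unstable once its area is large compared to its boundary. Let $\widetilde M$ be the universal cover of $M$. For a smooth regular curve $\gamma$ parametrized by arc length, write $\TC(\gamma)=\int|\nabla_{\gamma'}\gamma'|\,ds$ for its total curvature.

\begin{thm}\label{thm: disks}
Let $M$ be as in Theorem \ref{thm: main}. There is a constant $C$ such that every stable minimal disk $u$ in $\widetilde M$ spanning a smooth regular Jordan curve $\gamma$ satisfies
$$\Area(u)\leq C\big(\Length(\gamma)+\TC(\gamma)\big).$$
\end{thm}

The constant depends only on $n$, a positive lower bound for the isotropic curvature, and a bound for the absolute value of the sectional curvature. The principle that hyperbolicity of a group reflects the absence of large conformal minimal disks goes back to Gromov \cite[\S 6.8]{Gr1}.

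\section{Preliminaries}
From now on, $M$ is as in Theorem \ref{thm: main}.

\subsection{The second variation}
We extend the metric and the curvature tensor $R$ complex multilinearly, and write $(v,w)$ for the extended metric. Set
$$|v|^2=(v,\bar v),\qquad \mathcal K(v,w)=(R(v,w)\bar w,\bar v),$$
with the sign for which $\mathcal K$ is the sectional curvature on real orthonormal pairs. A vector is \textit{isotropic} if $(v,v)=0$, and a complex plane is \textit{totally isotropic} if all of its vectors are isotropic. PIC means that $\mathcal K(v,w)>0$ whenever $v,w$ is a basis of a totally isotropic plane.

By compactness, there is $\sigma>0$ such that $\mathcal K(v,w)\geq \frac{\sigma}{2}|v|^2|w|^2$ for all such bases with $(v,\bar w)=0$. We also fix $K_0>0$ bounding the absolute value of the sectional curvature. Constants denoted $C,C_1,C_2,\dots$ depend only on $M$.

Let $u$ be a nonconstant conformal harmonic map from a Riemann surface to $M$ or $\widetilde M$, and let $z=x+iy$ be a local coordinate. The pullback $E$ of the complexified tangent bundle is a holomorphic bundle with Cauchy--Riemann operator $\nabla_{\bar z}$. The pairing of two holomorphic sections is a holomorphic function. The section $u_z$ is holomorphic and isotropic, so it spans a holomorphic line subbundle $L\subset E$, which is defined at the branch points as well. The Hermitian extension of the second variation of energy is
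\begin{equation}\label{eq: energy}
I(s)=4\int\big(|\nabla_{\bar z}s|^2-\mathcal K(s,u_z)\big)\,dxdy;
\end{equation}
see \cite{MM}. On a closed surface, the Morse index of $u$ equals the index of this Hermitian form.

The orthogonal complement $N$ of $L\oplus \bar L$ is the complexified normal bundle. It has rank $n-2$, it is smooth across the branch points, and it is holomorphic for $\nabla^\perp_{\bar z}$. For a compactly supported section $s$ of $N$, the second variation of area is
\begin{equation}\label{eq: area}
Q(s)=4\int\big(|\nabla^\perp_{\bar z}s|^2-|(\nabla_z s)^\top|^2-\mathcal K(s,u_z)\big)\,dxdy;
\end{equation}
see \cite{FS}. We call $u$ \textit{stable} if $Q\geq 0$. By the logarithmic cut-off, it suffices to test sections that vanish near the branch points \cite{Mi}.

We write the induced metric as $e^{2\lambda}|dz|^2$, and denote its area form, Laplacian, and Gauss curvature by $dA$, $\Delta$, and $K$. For a smooth function $f$, the forms $|\nabla f|^2dA$ and $\Delta f\,dA$ are conformally invariant, so they make sense at the branch points.

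Suppose that $u$ is stable, that $s$ is an isotropic holomorphic section of $N$ on a compact domain $\overline\Omega$, and that $f$ is a smooth real function vanishing on $\partial\Omega$. Since $|u_z|^2=e^{2\lambda}/2$, applying \eqref{eq: area} to $fs$ gives
\begin{equation}\label{eq: stability}
\sigma\int_\Omega f^2|s|^2\,dA\leq \int_\Omega|\nabla f|^2|s|^2\,dA.
\end{equation}

\subsection{Minimal disks}\label{sec: disks}
Let $\gamma\subset\widetilde M$ be a smooth regular Jordan curve, and let $\D\subset\C$ be the unit disk. A \textit{minimal disk spanning} $\gamma$ is a smooth conformal harmonic map $u:\overline\D\to\widetilde M$ that sends $\partial\D$ homeomorphically onto $\gamma$. By Morrey \cite{Mo} and Heinz and Hildebrandt \cite{HH}, every such $\gamma$ is spanned by a minimal disk that has least area among disks. In particular, this disk is stable.

A minimal disk has finitely many branch points in $\overline\D$ \cite{HH}. The Gauss--Bonnet formula with interior and boundary branch points (see \cite[\S 2.11]{DHT}) gives $-\int_\D K\,dA\leq \TC(\gamma)$.

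Let $\II$ be the second fundamental form, and define the measure
$$d\nu=(1+|\II|^2)\,dA.$$
By the Gauss equation, $K\leq K_0-\frac12|\II|^2$. Therefore
\begin{equation}\label{eq: GB}
\nu(\D)\leq(1+2K_0)\Area(u)+2\TC(\gamma).
\end{equation}

\subsection{Normalized holomorphic frames}
The lemma below replaces Grothendieck's splitting theorem. It can also be viewed as the Dirichlet problem for flat Hermitian metrics \cite{Don}. Put $k=n-2\geq 2$.

\begin{lem}\label{lem: frame}
Let $u$ be a minimal disk, and let $\Omega$ be a smoothly bounded Jordan domain with $\overline\Omega\subset\D$. There is a holomorphic frame $s_1,\dots,s_k$ of $N|_\Omega$, smooth on $\overline\Omega$, such that $(s_a,s_b)=\delta_{ab}$ and the function $w=\frac1k\sum_a|s_a|^2$ satisfies
$$w=1\ \text{ on }\partial\Omega,\qquad w\geq 1,\qquad \Delta\log w\,dA\geq -C_1\,d\nu.$$
\end{lem}

\begin{proof}
Holomorphic vector bundles on $\D$ are trivial. Choose a holomorphic frame $s$ and a smooth real orthonormal frame $e$ of $N$. Regard them as row vectors, and write $s=eg$ with $g$ valued in $GL_k(\C)$.

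Identify $\overline\Omega$ with $\overline\D$ by a Riemann map. By \cite[Theorem 8.1.1]{PS}, the smooth loop $g|_{\partial\Omega}$ factors as $g_ug_+$, where $g_u$ is unitary and $g_+$ extends to a holomorphic map $\Omega\to GL_k(\C)$ that is smooth up to the boundary. Replacing $s$ by $sg_+^{-1}$, we may assume that $g$ is unitary on $\partial\Omega$.

The matrix $B=\big((s_a,s_b)\big)=g^Tg$ is holomorphic and invertible, and it is unitary on $\partial\Omega$. The maximum principle gives $\|B\|\leq 1$ for the operator norm, and also $|\det B|=1$. Hence $B$ is unitary throughout $\Omega$. Then $\sum|B_{ab}|^2$ is constant, and so $B$ is constant. A symmetric unitary matrix has the form $U^TU$ with $U$ unitary, so after replacing $s$ by $sU^{-1}$ we have $B=I$.

Now $w=\frac1k\operatorname{tr}(g^*g)$. This equals $1$ on $\partial\Omega$, and it is at least $|\det g|^{2/k}=1$ everywhere.

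Finally, $kw$ is the squared norm of a nowhere vanishing holomorphic section of $N^{\oplus k}$. Thus $\Delta\log w$ is bounded below by a fixed negative multiple of the norm of the normal curvature. By the Ricci equation, that norm is at most $C(1+|\II|^2)$.
\end{proof}

\section{Proof of main Theorems}
In this section we take Theorem \ref{thm: disks} as given. It is proved in \S\ref{sec: large}.

\subsection{Pencils of variations}
The improvement in the index bound rests on the following observation.

\begin{lem}\label{lem: pencil}
Let $V$ be a finite dimensional complex vector space with a complex quadratic form $q$ and a Hermitian form $I$. Suppose that $I(s)<0$ for every nonzero $s$ with $q(s)=0$. Then $I$ is negative definite on a subspace of dimension at least $\dim V-1$.
\end{lem}

\begin{proof}
Otherwise, diagonalizing $I$ produces independent vectors $s_1,s_2$ such that $I\geq 0$ on their span. By hypothesis, $q(s_2)\neq 0$. So $y\mapsto q(s_1+ys_2)$ is a polynomial of degree two, and it has a root $y_0\in\C$. Then $I(s_1+y_0s_2)<0$, which is a contradiction.
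\end{proof}

\subsection{Proof of Theorem \ref{thm: index}}
We need the existence theorem of Micallef and Moore.

\begin{thm}[\cite{MM}]\label{thm: MM}
If a closed Riemannian manifold has $\pi_j\neq 0$ for some $j\geq 2$, then it admits a nonconstant harmonic map from $S^2$ of Morse index at most $j-2$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm: index}]
A nonconstant harmonic map $u:S^2\to M$ is conformal. Since $du$ defines a nonzero holomorphic map from the tangent bundle of $S^2$ to $L$, the degree $d$ of $L$ is at least $2$.

Let $L^0\subset E$ be the holomorphic subbundle of vectors $s$ with $(s,L)=0$. It has rank $n-1$ and contains $L$. As $\deg E=0$ and $E/L^0\cong L^*$, we have $\deg L^0=d$. By Riemann--Roch,
$$\dim H^0(L^0)\geq d+n-1,\qquad \dim H^0(L)=d+1.$$
Choose a complement $V$ of $H^0(L)$ in $H^0(L^0)$. Then $\dim V\geq n-2$.

For $s\in V$, the function $q(s)=(s,s)$ is holomorphic on $S^2$, hence constant. This defines a quadratic form on $V$. Suppose that $s\neq 0$ and $q(s)=0$. Since $s$ is not a section of $L$, the vectors $s$ and $u_z$ are independent outside a finite set, and there they span a totally isotropic plane. By \eqref{eq: energy},
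$$I(s)=-4\int\mathcal K(s,u_z)\,dxdy<0.$$
Lemma \ref{lem: pencil} shows that $u$ has index at least $n-3$. If $\pi_j(M)\neq 0$ with $j\geq 2$, then Theorem \ref{thm: MM} forces $j-2\geq n-3$, that is, $j\geq n-1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: hyperbolic}}
Fix $r>0$ much smaller than the convexity radius of $M$. Let $c$ be a Lipschitz loop of length $\ell$ in $\widetilde M$, and divide it into $m$ arcs of length at most $r$, with $3\leq m\leq \ell/r+3$.

Perturb the division points slightly and join consecutive ones by minimizing geodesics. As $n\geq 3$, a generic perturbation gives an embedded polygon. Rounding its corners, we obtain a smooth regular Jordan curve $\gamma$ with
$$\Length(\gamma)+\TC(\gamma)\leq Cm.$$
The curves $c$ and $\gamma$ are joined by a Lipschitz annulus of area at most $Cm$, obtained by coning off $m$ loops of length at most $10r$.

By \S\ref{sec: disks} and Theorem \ref{thm: disks}, the curve $\gamma$ bounds a smooth disk of area at most $Cm$. Thus $c$ bounds a Lipschitz disk of area at most $C(\ell+1)$.

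By the filling theorem (see \cite{Bri}), the Dehn function of $\pi_1(M)$ is equivalent to the filling area function of $\widetilde M$, so it is linear. A finitely presented group with linear Dehn function is word hyperbolic \cite{Gr1}. \qed

\subsection{Proof of Theorem \ref{thm: main}}
We quote two results. The first is an obstruction to positive scalar curvature.

\begin{thm}[\cite{Ro}, \cite{KSk}]\label{thm: Rosenberg}
Let $X$ be a closed oriented manifold of positive scalar curvature whose universal cover is spin. Suppose that $\Gamma=\pi_1(X)$ is word hyperbolic, and let $\iota:X\to B\Gamma$ be the classifying map. Then $\langle \widehat A(X)\cup\iota^*a,[X]\rangle=0$ for all $a\in H^*(B\Gamma;\Q)$.
\end{thm}

Rosenberg \cite[\S 3]{Ro} proves this vanishing under the strong Novikov conjecture, which holds for hyperbolic groups by Kasparov and Skandalis \cite{KSk}. When $X$ itself is not spin, a central extension of $\Gamma$ by $\Z/2$ acts on the spinors of the universal cover. That extension is again hyperbolic.

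\begin{thm}[\cite{Dun}, \cite{KPS}]\label{thm: Dunwoody}
Let $\Gamma$ be a finitely generated group with $H^2(\Gamma;V)=0$ for every $\Q\Gamma$-module $V$. Then $\Gamma$ is virtually free.
\end{thm}

Indeed, the hypothesis says that $\Gamma$ has rational cohomological dimension at most one. By \cite{Dun}, $\Gamma$ is the fundamental group of a graph of finite groups. The graph may be taken finite since $\Gamma$ is finitely generated, and then \cite{KPS} applies.

\begin{proof}[Proof of Theorem \ref{thm: main}]
After passing to a double cover if necessary, we may assume that $M$ is oriented. Let $\Gamma=\pi_1(M)$, and let $\iota:M\to B\Gamma$ be the classifying map.

By Theorem \ref{thm: index}, $\widetilde M$ is $(n-2)$-connected. In particular, it is $2$-connected and hence spin. The scalar curvature of $M$ is positive \cite{MW}, and $\Gamma$ is hyperbolic by Theorem \ref{thm: hyperbolic}. Applying Theorem \ref{thm: Rosenberg} to classes $a$ of degree $n$, we find that $\iota_*[M]\in H_n(\Gamma;\Z)$ is a torsion class.

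Let $V$ be a $\Q\Gamma$-module. One can build $B\Gamma$ from $M$ by attaching cells of dimension at least $n$. So $\iota$ induces isomorphisms on homology and cohomology with coefficients in $V$ in all degrees up to $n-2$. Since $2\leq n-2$, each of the maps
$$H^2(\Gamma;V)\xrightarrow{\ \iota^*\ }H^2(M;V)\xrightarrow{\ \cap[M]\ }H_{n-2}(M;V)\xrightarrow{\ \iota_*\ }H_{n-2}(\Gamma;V)$$
is an isomorphism, the middle one by Poincar\'e duality.

By naturality, the composition is $\alpha\mapsto\alpha\cap\iota_*[M]$. This map is zero, because $\iota_*[M]$ is torsion and the target is a rational vector space. We conclude that $H^2(\Gamma;V)=0$, and Theorem \ref{thm: Dunwoody} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: cover}]
By Theorem \ref{thm: main}, $M$ has an orientable finite cover $M'$ with free fundamental group. If that group is trivial, then $M'$ is homeomorphic to $S^n$ by \cite{MM}. Otherwise we apply \cite{GS}: a closed orientable PIC manifold of dimension $n\geq 5$ with free fundamental group is homeomorphic to a connected sum of copies of $S^{n-1}\times S^1$.

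For $n=5,6$, the smoothings of a closed topological $n$-manifold that admits one are classified up to isotopy by its third cohomology with coefficients in $\Z/2$. This is because the only nonzero homotopy group of $\mathrm{Top}/\mathrm O$ in degrees at most $6$ is $\pi_3=\Z/2$; see \cite{KS}. Since $H^3(M';\Z/2)=0$, the smooth structure on $M'$ is the standard one.
\end{proof}

\section{Large stable disks}\label{sec: large}
It remains to prove Theorem \ref{thm: disks}. Fix a stable minimal disk $u$ spanning $\gamma$, and set
$$A=\Area(u),\qquad \ell=\Length(\gamma),\qquad \epsilon=\sigma/4.$$
We need two lemmas. The first is the only place where stability is used.

\begin{lem}\label{lem: main computation}
Let $\Omega$ be a smoothly bounded Jordan domain with $\overline\Omega\subset\D$. Suppose that $\chi\in C^\infty(\overline\Omega)$ satisfies $0\leq\chi\leq 1$, $\Delta\chi=\epsilon\chi$, and $\chi|_{\partial\Omega}=1$. Then
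$$\int_\Omega dA\leq C_2\Big(\int_\Omega|\nabla\chi|^2\,dA+\int_\Omega\chi\,d\nu\Big).$$
\end{lem}

\begin{proof}
Take $s_1,\dots,s_k$ and $w$ from Lemma \ref{lem: frame}. For $a<b$, the sections $s_a\pm is_b$ are holomorphic and isotropic, and
$$\sum_{a<b}\big(|s_a+is_b|^2+|s_a-is_b|^2\big)=2k(k-1)w.$$
Summing \eqref{eq: stability} over these sections, we obtain
\begin{equation}\label{eq: weighted}
\sigma\int_\Omega f^2w\,dA\leq\int_\Omega|\nabla f|^2w\,dA
\end{equation}
for every smooth $f$ vanishing on $\partial\Omega$.

We choose $f=1-\chi/w$, which is close to $1$ wherever $w$ is large. Write $v=\log w\geq 0$. Then $\nabla f=-e^{-v}(\nabla\chi-\chi\nabla v)$. Using $0\leq\chi\leq 1\leq w$, we get
$$f^2w\geq w-2\chi,\qquad |\nabla f|^2w\leq 2|\nabla\chi|^2+2\chi e^{-v}|\nabla v|^2.$$
Inserting these into \eqref{eq: weighted} yields
\begin{equation}\label{eq: tested}
\sigma\int_\Omega w\,dA\leq\int_\Omega\big(2\sigma\chi+2|\nabla\chi|^2+2\chi e^{-v}|\nabla v|^2\big)\,dA.
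\end{equation}

To estimate the last term, let $\Theta=v-1+e^{-v}$, so that $0\leq\Theta\leq v\leq w$. By Lemma \ref{lem: frame},
$$\Delta\Theta\,dA=\big(e^{-v}|\nabla v|^2+(1-e^{-v})\Delta v\big)\,dA\geq e^{-v}|\nabla v|^2\,dA-C_1\,d\nu.$$
As $v=0$ on $\partial\Omega$, both $\Theta$ and $d\Theta$ vanish there. Green's identity therefore has no boundary terms, and
$$\int_\Omega\chi\Delta\Theta\,dA=\int_\Omega\Theta\Delta\chi\,dA=\epsilon\int_\Omega\chi\Theta\,dA\leq\epsilon\int_\Omega w\,dA.$$
It follows that
$$\int_\Omega\chi e^{-v}|\nabla v|^2\,dA\leq\epsilon\int_\Omega w\,dA+C_1\int_\Omega\chi\,d\nu.$$
We substitute this into \eqref{eq: tested}. Since $2\epsilon=\sigma/2$ and $dA\leq d\nu$, the result is
$$\frac\sigma2\int_\Omega w\,dA\leq 2\int_\Omega|\nabla\chi|^2\,dA+2(\sigma+C_1)\int_\Omega\chi\,d\nu.$$
The lemma follows because $w\geq 1$.
\end{proof}

Now define
$$\mathcal E=\inf\Big\{\int_\D\big(|\nabla\zeta|^2+\epsilon\zeta^2\big)\,dA\ :\ \zeta\text{ is Lipschitz on }\overline\D,\ \zeta|_{\partial\D}=1\Big\}.$$
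The second lemma says that $\mathcal E$ is small compared to $A$ whenever $\ell$ is. The only curvature information it uses is $K\leq K_0$.

\begin{lem}\label{lem: capacity}
For every $S\geq 1$, we have $\mathcal E\leq 2A/S+C_3e^{2K_0S}\ell$.
\end{lem}

\begin{proof}
Let $\Delta_0$ and $\nabla_0$ be the Euclidean operators on $\D$. Let $\varphi\geq 0$ solve $\Delta_0\varphi=-e^{2\lambda}$ with $\varphi|_{\partial\D}=0$. Testing this equation against $\min(\varphi,S)$ gives
\begin{equation}\label{eq: torsion}
\int_{\{\varphi<S\}}|\nabla\varphi|^2\,dA=\int_\D\min(\varphi,S)\,dA\leq SA.
\end{equation}

Away from the branch points, $\Delta_0\lambda=-Ke^{2\lambda}\geq-K_0e^{2\lambda}$, and at the branch points $\lambda=-\infty$. Hence $\lambda-K_0\varphi$ is subharmonic. The function $e^{(\lambda-K_0\varphi)/2}$ is then subharmonic as well, and it is continuous on $\overline\D$. Let $P>0$ be the harmonic function with boundary values $e^{\lambda/2}$. By the maximum principle,
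\begin{equation}\label{eq: metric}
e^{2\lambda}\leq e^{2K_0\varphi}P^4.
\end{equation}

Set $\tau=(1-|z|)P^2$. Harnack's inequality gives $|\nabla_0P|\leq 2P/(1-|z|)$, so $|\nabla_0\tau|\leq 5P^2$. Let $m(\theta)=\sup_{0\le r<1}P(re^{i\theta})$. By the Hardy--Littlewood maximal inequality in $L^2$,
$$\int_0^{2\pi}m^2\,d\theta\leq C\int_0^{2\pi}e^{\lambda(e^{i\theta})}\,d\theta=C\ell.$$
On $\{\tau<1\}$ we have $P^2\leq\min\big(m(\theta)^2,(1-r)^{-1}\big)$, and consequently
\begin{equation}\label{eq: collar}
\int_{\{\tau<1\}}P^4\,dxdy\leq\int_0^{2\pi}\!\!\int_0^\infty\min(m^4,t^{-2})\,dt\,d\theta=2\int_0^{2\pi}m^2\,d\theta\leq C\ell.
\end{equation}

Take $\zeta=\max(1-\tau-\varphi/S,0)$. This function is Lipschitz, equals $1$ on $\partial\D$, and vanishes outside $\{\tau<1\}\cap\{\varphi<S\}$. From \eqref{eq: torsion} and \eqref{eq: collar}, and from \eqref{eq: metric} and \eqref{eq: collar} respectively,
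$$\int_\D|\nabla\zeta|^2\,dA\leq C\ell+\frac{2A}{S},\qquad \int_\D\zeta^2\,dA\leq Ce^{2K_0S}\ell.$$
These two bounds prove the lemma.
\end{proof}

The curvature measure $\nu$ may concentrate near $\partial\D$, where Lemma \ref{lem: main computation} would gain nothing. We get around this by averaging over a family of subdomains.

\begin{proof}[Proof of Theorem \ref{thm: disks}]
The infimum $\mathcal E$ is attained by the smooth solution of $\Delta_0\chi=\epsilon e^{2\lambda}\chi$ with $\chi|_{\partial\D}=1$. By the maximum principle, $0<\chi\leq 1$.

Let $c\in(0,1)$ be a regular value of $\chi$. The set $\{\chi<c\}$ is relatively compact in $\D$, and it has finitely many components, each with smooth boundary. Since $\chi$ is subharmonic, the components are simply connected. Applying Lemma \ref{lem: main computation} to $\chi/c$ on each of them and summing, we obtain
$$\int_{\{\chi<c\}}dA\leq C_2\Big(\frac{\mathcal E}{c^2}+\int_{\{\chi<c\}}\frac\chi c\,d\nu\Big).$$
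The complementary set $\{\chi\geq c\}$ has area at most $\mathcal E/(\epsilon c^2)$. By Sard's theorem, for almost every $c\in(0,1)$ we therefore have
\begin{equation}\label{eq: level}
A\leq C_4\Big(\frac{\mathcal E}{c^2}+\int_{\{\chi<c\}}\frac\chi c\,d\nu\Big).
\end{equation}

For $T>0$, integrate \eqref{eq: level} against $dc/c$ over $[e^{-T},1]$. At each point of the disk, $\int_\chi^1\chi c^{-2}\,dc\leq 1$. So Fubini's theorem gives
$$TA\leq C_4\big(e^{2T}\mathcal E+\nu(\D)\big).$$
Combining this with \eqref{eq: GB} and Lemma \ref{lem: capacity}, we find that for all $S\geq 1$,
$$TA\leq C_4\Big(\frac{2e^{2T}}{S}+1+2K_0\Big)A+C_3C_4e^{2T+2K_0S}\ell+2C_4\TC(\gamma).$$
Choose $T=C_4(2+2K_0)+1$ and then $S=2e^{2T}$. The coefficient of $A$ on the right becomes $T-1$, and we arrive at $A\leq C(\ell+\TC(\gamma))$.
\end{proof}

\end{document}
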